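\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\calE{\mathscr{E}}
\def\tE{\widetilde{\mathscr{E}}}
\def\calH{\mathscr{H}}
\def\calO{\mathscr{O}}
\def\calP{\mathscr{P}}
\def\calX{\mathscr{X}}
\def\GC{\mathscr{GC}}
\def\sG{\mathsf{G}}
\def\hG{\widehat{\mathsf{G}}}
\def\Gr{\mathsf{Gr}}
\def\Vac{\mathsf{Vac}}
\def\bD{\mathbf{D}}
\def\Diff{\mathrm{Diff}}
\def\Emb{\mathrm{Emb}}
\def\Map{\mathrm{Map}}
\def\Conf{\mathrm{Conf}}
\def\Der{\mathrm{Der}}
\def\FM{\mathrm{FM}}
\def\fr{\mathrm{fr}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\hofib}{hofib}
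\DeclareMathOperator{\Int}{Int}
\newcommand{\p}{\partial}

\begin{document}

\title[Families of $4$-disks realizing all graph homology]{Families of diffeomorphisms and concordances of $D^4$\\ realizing all graph homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kontsevich classes map $\pi_*B\Diff_\p(D^4)\otimes\R$ onto the entire even graph homology, with no restriction on the valence of the graphs. Hence the Kontsevich classes of $D^4$-bundles are algebraically independent, and the rational homotopy of $\Diff(S^4)$ grows faster than exponentially. The realizing families lift to concordances. The geometric input is a surjectivity theorem for the Goodwillie--Weiss tower of self-embeddings of a punctured connected sum of copies of $S^2\times S^2$, which lies outside the range of the convergence theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
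\tableofcontents

\section{Results}\label{s:results}
\subsection{Realization of graph homology in dimension four}
For a compact manifold $X$ we write $\Diff_\p(X)$ for the group of its diffeomorphisms supported away from $\p X$. Kontsevich \cite{Ko94} constructed characteristic classes of disk bundles out of graph cocycles.

We recall the graph complex $\GC$ relevant to dimension four. It is generated over $\R$ by connected graphs without tadpoles (self-loops), with all vertices of valence at least three, and with ordered edges. Reordering the edges multiplies a graph by the sign of the permutation. A graph with $e$ edges and $v$ vertices has \emph{degree} $n=3e-4v$ and \emph{loop order} $g=e-v+1$. The differential is the alternating sum of the edge contractions. Let $\calH_{n,g}$ be the dual of the cohomology of $\GC$ in degree $n$ and loop order $g$, and let $\calH_n=\bigoplus_g\calH_{n,g}$ be the \emph{graph homology}. One has $n\geq g-1$, with equality exactly for trivalent graphs. Together with Willwacher's theorem \cite[Theorem~1.1]{Wi15} this gives
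\begin{equation}\label{eq:range}
\calH_{n,g}=0\quad\mbox{unless}\quad g-1\leq n\leq 2g-4.
\end{equation}
The same theorem identifies $\calH_{2g-4,g}$ with the weight $g$ part of the Grothendieck--Teichm\"uller Lie algebra.

Let $\Diff_\sqcup(D^4\times I)$ be the group of concordances, that is, of diffeomorphisms fixed near $D^4\times\{0\}\cup S^3\times I$. Restriction to $D^4\times\{1\}$ and evaluation of the Kontsevich classes give homomorphisms
\begin{equation*}
\pi_nB\Diff_\sqcup(D^4\times I)\otimes\R\xrightarrow{\ \p_*\ }
\pi_nB\Diff_\p(D^4)\otimes\R\xrightarrow{\ Z\ }\calH_n\qquad(n\geq2).
\end{equation*}
Watanabe realized the trivalent classes by graph surgery, thereby disproving the $4$-dimensional Smale conjecture. Botvinnik and Watanabe lifted these families to concordances.

\begin{Thm}[\cite{Wa18,Wa21,BW22}]\label{thm:trivalent}
For $n\geq2$, the composite of $Z\circ\p_*$ with the projection to the trivalent part $\calH_{n,n+1}$ is surjective.
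\end{Thm}

Our main result removes the restriction to trivalent graphs.

\begin{Thm}[Theorem~\ref{thm:precise}]\label{thm:main}
For every $n\geq2$ the homomorphism
\begin{equation*}
Z:\pi_nB\Diff_\p(D^4)\otimes\R\to\calH_n
\end{equation*}
is surjective, and so is $Z\circ\p_*$.
\end{Thm}

\begin{Cor}\label{cor:main}
\begin{enumerate}
\item The Kontsevich classes are algebraically independent in dimension four: the free graded commutative algebra on $H^*(\GC)$ injects into the real cohomology of the classifying space $B\Diff^\fr_\p(D^4)$ of framed $D^4$-bundles.
\item For every $0<c<(2\pi e)^{-1}$ and all sufficiently large even $g$,
\begin{equation*}
\sum_{n=g-1}^{2g-4}\dim\pi_nB\Diff_\p(D^4)\otimes\Q>(cg)^g.
\end{equation*}
\item $\pi_nB\Diff_\p(D^4)\otimes\Q\neq0$ for $n=6$ and for all even $n\geq10$.
\item Statements {\rm(2)} and {\rm(3)} also hold for $\pi_nB\Diff(S^4)$, for $\pi_nB\Diff_\sqcup(D^4\times I)$, and for $\pi_{n+4}\mathrm{Top}(4)$.
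\end{enumerate}
\end{Cor}

\begin{Rem}
\begin{enumerate}
\item Botvinnik and Watanabe \cite{BW26} have extended graph surgery to graphs of excess $2e-3v\leq\mu$ in even dimensions $d\geq2\mu^2+8\mu+10$, and they announce that the resulting homology classes of excess less than $\mu$ are detected by the Kontsevich classes. Their first example, the five-spoke wheel, requires $d\geq34$. For $d=4$ this is the class of degree $6$ in Corollary~\ref{cor:main}\,(3).
\item We do not determine the kernel of $Z$. Also, our concordances use handles of indices $2$ and $3$, so the application to positive scalar curvature in \cite{BW22} does not follow for the new classes.
\end{enumerate}
\end{Rem}

\subsection{Embedding calculus in codimension two}
Let $W_0$ be the connected sum of $m$ copies of $S^2\times S^2$ with an open ball removed. Put $W=W_0\cup S^3\times[0,\infty)$ and fix a framing of $W$. Let $\calE(W_0,W)$ be the space of framed embeddings, and let $T_k\calE(W_0,W)$ be its Goodwillie--Weiss tower \cite{We99}. The first stage is $\Map(W_0,W)$. Since $W_0$ has handles of codimension two, the convergence theorem of \cite{GW,GK} does not apply. The following substitute produces our bundles.

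\begin{Thm}\label{thm:tower}
Let $m\geq1$ and $n\geq3$. For every $k$ there is $K\geq k$ with the following property. If $z\in\pi_nT_K\calE(W_0,W)$ maps to zero in $\pi_n\Map(W_0,W)$, then the image of $z$ in $\pi_nT_k\calE(W_0,W)$ comes from $\pi_n\calE(W_0,W)$.
\end{Thm}

\begin{Rem}
Several ideas below are taken from earlier work. The passage from self-embeddings of $W_0$ to diffeomorphisms of disks is due to Weiss \cite{We21}, and was developed in dimensions at least six by Kupers and Randal-Williams \cite{KRW}. Krannich and Kupers \cite{KK} compare diffeomorphisms with their embedding calculus approximation in dimensions at least five. We use Cerf's half-disk argument as in the light bulb theorem of Kosanovi\'c and Teichner \cite{KT}, and cosimplicial models as in Sinha \cite{Si}. The decorated graphs and their action on configuration spaces come from Campos and Willwacher \cite{CW,Wi23}, and Lemma~\ref{lem:xi} follows the method of Felder, Naef and Willwacher \cite{FNW}. Weyl algebras were used to encode configuration space integrals by Markarian \cite{Ma}.

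The main new step is Proposition~\ref{prop:descent}. We cover the target by open sets in which the light bulb trick applies, and show that the Taylor tower is recovered from the embedding spaces of these open sets.
\end{Rem}

\subsection{Conventions}
\begin{itemize}
\item Corners are rounded, and isotopy equivalent manifolds are identified when only their embedding spaces matter.
\item For a codimension zero submanifold $X$ of a framed $4$-manifold $N$, we let $\calE(X,N)$ be the homotopy fiber of the derivative $\Emb_\p(X,N)\to\Map_\p(X,GL_4(\R))$. The subscript $\p$ means that maps are fixed near $X\cap\p N$. The base point is the inclusion, and $\calE(X,N)_0$ is its component. If $X$ consists of $r$ interior balls, then $\calE(X,N)\simeq\Conf_r(N)$.
\item Limits, colimits, realizations $|-|$ and totalizations are homotopy invariant ones. For a cosimplicial abelian group, $N^s$ denotes the normalized cochains and $\pi^s$ their cohomology.
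\item A map of towers of pointed spaces, possibly with several indices, is a \emph{pro-equivalence} if it induces isomorphisms of pro-groups on $\pi_n$ for all $n\geq2$. By the five lemma, finite limits preserve pro-equivalences.
\item Complexes are real and cohomologically graded, and the Koszul sign rule is in force.
\end{itemize}

\section{The Kontsevich classes and the manifold $W$}\label{s:setup}
A framed $(D^4,\p)$-bundle over $B$ extends to a framed $\R^4$-bundle $E_0\to B$ which is standard outside the unit ball. Let $\overline C_r(E_0)$ be the fiberwise Fulton--MacPherson compactification of its configuration space of $r$ points, in which points may collide or go to infinity. Let $\eta$ be the unit round volume form of $S^3$. A \emph{propagator} is a closed symmetric $3$-form $P$ on $\overline C_2(E_0)$ whose boundary value is the pullback of $\eta$ by the direction map determined by the framing. For a graph with $v$ vertices set
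\begin{equation*}
\phi_{E_0}(\Gamma)=\pm\int_{\overline C_v(E_0)\to B}\ \bigwedge_{\text{edges }ij}P(x_i,x_j).
\end{equation*}
With suitable signs depending only on $v$, this is a cochain map from $\GC$ to the forms on $B$. Its effect on cohomology is independent of $P$ (\cite{Ko94}, \cite[\S2]{Wa21}). For $B=S^n$, the class $Z(E_0)\in\calH_n$ is represented by $\Gamma\mapsto\int_{S^n}\phi_{E_0}(\Gamma)$. The homotopy groups of $\Omega^4SO(4)$ are finite, so forgetting the framing is a rational isomorphism on $\pi_n$ for $n\geq2$. This defines $Z$.

Let $t$ be the coordinate on the end $S^3\times[0,\infty)$ of $W$, extended by zero over $W_0$. After a homotopy, the framing is translation invariant on the end and is the coordinate framing on $D^3\times[0,\infty)$ for a small disk $D^3\subset S^3$. We write $W\#E_0$ for the framed $W$-bundle obtained by inserting $E_0$ into a small ball in $D^3\times(0,\infty)$. We will prove Theorem~\ref{thm:main} in the following form.

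\begin{Thm}\label{thm:precise}
Let $n\geq4$ and $m\geq n+1$. Consider the framed $(D^4,\p)$-bundles $E_0\to S^n$ for which $W\#E_0$ is trivial as a framed bundle, relative to a neighborhood of infinity.
\begin{enumerate}
\item Their invariants $Z(E_0)$ span $\calH_n$.
\item Each of them is the top face of a bundle with structure group $\Diff_\sqcup(D^4\times I)$ which has a fiberwise handle decomposition with $m$ handles of index $2$ and $m$ handles of index $3$.
\end{enumerate}
\end{Thm}

Section~\ref{s:tower} proves Theorem~\ref{thm:tower}. Sections~\ref{s:graphs} and~\ref{s:integrals} turn a graph homology class into a real homotopy class of the Taylor tower. Section~\ref{s:character} constructs an invariant of the tower which recovers both this graph class and the Kontsevich classes of actual bundles.

\section{The light bulb trick and the Taylor tower}\label{s:tower}
\subsection{Cutting handles}
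A \emph{gap set} is a nonempty finite union $G$ of open intervals whose closures are disjoint and lie in $(0,1)$. Gap sets form a poset $\calP$ under inclusion. The functor $G\mapsto\pi_0G$ exhibits the simplex category as the $\infty$-categorical localization of $\calP$ at the inclusions which are bijective on $\pi_0$ (see \cite[Proposition~2.19, Lemma~3.11]{AF}). Thus an isotopy invariant functor of $G$ is a cosimplicial or simplicial object, with the same limit or colimit. We indicate this by writing $\bullet$ for $G$. In particular, $\calP$ is contractible.

Suppose that $X$ has a distinguished family of handles of index $1$ or $2$. We obtain $X_G$ by deleting $G\times D^3$ from each distinguished $1$-handle $I\times D^3$, or $G\times(\frac13,\frac23)\times D^2$ from each distinguished $2$-handle $I\times I\times D^2$. If $G$ has $s+1$ components, each handle is replaced by $s$ handles of index one less. The codegeneracies of the cosimplicial space $\calE(X_\bullet,N)$ forget these handles.

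We use three facts from embedding calculus. They pass from ordinary to framed embeddings by taking fibers.
\begin{itemize}
\item[(E1)] If $X$ has only handles of index $\leq1$ relative to $X\cap\p N$, the connectivity of $\calE(X,N)\to T_k\calE(X,N)$ tends to infinity with $k$, uniformly in $N$ (\cite[Corollary~2.5]{GW}, \cite{GK}).
\item[(E2)] Let $q\leq1$ and $s\geq2$. If $Q_1,\dots,Q_s$ are disjoint families of $q$-handles on $\p N$, the total fiber of the cube $S\mapsto\calE(\bigcup_{i\in S}Q_i,N)$ is $((2-q)s-2)$-connected \cite{GK}.
\item[(E3)] $T_k\calE(X,N)\simeq\Tot_sT_k\calE(X_\bullet,N)$ for $s\geq k$. Indeed, $\Tot_s$ is the limit of the punctured cube given by $s+1$ disjoint gaps \cite{Si}, and $T_k$ is polynomial of degree $\leq k$ \cite{We99}.
\end{itemize}
If all $X_G$ have only handles of index $\leq1$, we obtain pro-equivalences
\begin{equation}\label{eq:models}
\{T_k\calE(X,N)\}_k\to\{\Tot_sT_k\calE(X_\bullet,N)\}_{s,k}\leftarrow\{\Tot_s\calE(X_\bullet,N)\}_s .
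\end{equation}
The same holds for two families of handles cut independently. If $X$ itself has only handles of index $\leq1$, then $\calE(X,N)$ maps to these towers by pro-equivalences, and to $\Tot\calE(X_\bullet,N)$ by an equivalence.

\begin{Lem}\label{lem:commute}
Let $[p]\mapsto Y_p$ be a simplicial object in cosimplicial pointed spaces, all of whose terms are connected and simple. Suppose that for all $p$ and all $t\geq1$,
\begin{equation*}
{\rm(a)}\ \ N^s\pi_tY_p=0\ \mbox{ for }s>t+1,\qquad
{\rm(b)}\ \ \pi^s\pi_tY_p=0\ \mbox{ for }2s>t+1.
\end{equation*}
Then $|\Tot Y|\to\Tot|Y|$ is an equivalence, and $|\Tot Y|\to\{\Tot_s|Y|\}_s$ is a pro-equivalence.
\end{Lem}
\begin{proof}
By simplicity the Postnikov sections fit into functorial fiber sequences
\begin{equation*}
P_tY\to P_{t-1}Y\to K_t:=K(\pi_tY,t+1).
\end{equation*}
We have $\pi_j\Tot K_t=\pi^{t+1-j}\pi_tY$, which vanishes for $j<(t+1)/2$ by (b). In particular $\Tot K_t$ is connected in each simplicial degree. Realization preserves fiber sequences with degreewise connected base \cite[Lemma~5.2]{Wal}. So both $|\Tot-|$ and $\Tot|-|$ preserve the displayed sequences.

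By (a), the normalized double complex of $\pi_tY$, shifted by $t+1$, is bounded in the cosimplicial direction and is connective in each simplicial degree. Hence $|\Tot K_t|$, $\Tot|K_t|$, and $\Tot_s|K_t|$ for $s\geq t+1$ are all the Eilenberg--MacLane space of its total complex. By induction on $t$,
\begin{equation*}
|\Tot P_tY|\simeq\Tot|P_tY|\simeq\Tot_s|P_tY|\qquad(s\geq t+1).
\end{equation*}
The connectivity of $|\Tot Y|\to|\Tot P_tY|$ tends to infinity with $t$, by the estimate for $\Tot K_t$. So does that of $\Tot_s|Y|\to\Tot_s|P_tY|$ for fixed $s$. Both assertions follow.
\end{proof}

\subsection{Disks with dual spheres in the boundary}
\begin{Def}
A \emph{light bulb pair} $(N,U)$ is obtained as follows. Take the boundary connected sum of $m$ copies of $D^2\times S^2$, and let $U$ consist of one $2$-handle $D^2\times(\mbox{disk})$ in each copy. Attach any number of $1$-handles away from $U$, remove an interior point outside $U$, and choose a framing.
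\end{Def}

\begin{Lem}\label{lem:bulb}
For a light bulb pair, the cosimplicial space $Y=\calE(U_\bullet,N)_0$ has simple terms and satisfies {\rm(a)} and {\rm(b)} of Lemma~\ref{lem:commute}. Moreover $\calE(U,N)\simeq\Tot Y$.
\end{Lem}
\begin{proof}
Condition (a) is (E2) with $q=1$. The manifold $D^2\times S^2$ is the exterior of an unknotted arc in $D^4$. Filling in these arcs gives $N'=N\cup L$, where $L$ consists of $m$ thickened arcs. The framing extends because $\pi_2SO(4)=0$. In each summand we may write $L=[1,2]\times I\times D^2$ and $U\cup L=[0,2]\times I\times D^2$, the latter meeting $\p N'$ in $(\{0\}\times I\cup[0,2]\times\p I)\times D^2$. Isotopy extension gives fiber sequences
\begin{equation}\label{eq:bulb}
\calE(U_G,N)\to\calE(U_G\cup L,N')\to\calE(L,N').
\end{equation}
There is also such a sequence with $U$ in place of $U_G$. Its total space is contractible, since $U\cup L$ is a collar on $3$-balls in $\p N'$.

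The base components in (\ref{eq:bulb}) are simple. Indeed, both $N$ and $N'$ have the form $(J\times I)\setminus\{\mathrm{pt}\}$ for a $3$-manifold $J$, and the sources are boundary parallel thickened arcs, which we may take to be vertical. We may also take the framing to be $I$-invariant outside a neighborhood of the vertical ray above the puncture. The $H$-space of framed embeddings of the same arcs in $J\times I$ then acts by stacking from below. The orbit map is onto on $\pi_1$, because a generic loop of arcs misses the ray. Therefore $\pi_1$ acts trivially on all homotopy groups.

The second map in (\ref{eq:bulb}) is an equivalence when $G$ is connected, so it is onto on homotopy groups for all $G$. Thus $\pi_t$ of (\ref{eq:bulb}) is a short exact sequence of cosimplicial abelian groups with constant quotient. In cosimplicial degree $s$, the source of the middle term consists of $s+1$ parallel arcs in each summand, the last of which contains $L$. Forgetting the last arc and sliding the preceding one into its place defines an operator $\sigma$ on $\pi_t$, taken to be zero for $s=0$. In degree $s$ it satisfies $\sigma d^{s+1}=\mathrm{id}$, and $\sigma d^i=d^i\sigma$ for $i\leq s$. So the middle term is acyclic. It follows that $\pi^s\pi_tY=0$ for $s\neq1$, which gives (b).

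It also follows, by the Postnikov tower, that $\Tot\calE(U_\bullet\cup L,N')_0$ is contractible. Comparing the two fiber sequences, we get $\calE(U,N)\simeq\Omega\calE(L,N')\simeq\Tot Y$.
\end{proof}

\subsection{A covering by light bulb pairs}
Write $W_0=h^0\cup U\cup V$. Here $h^0$ is a $0$-handle, and $U$ and $V$ each consist of $m$ handles of index $2$, attached along the two components of $m$ split Hopf links. Put $M=W\setminus\Int h^0$.

We use an explicit model. Let $S^2=D_-\cup D_+$, and choose a disk $D'\subset\Int D_-$ containing a segment $[0,1]$. For $m=1$ take $h^0=D_-\times D_-$, so that
\begin{equation*}
M=(D_+\times S^2\cup S^2\times D_+)\setminus\{\infty\},\qquad U=D_+\times D',\qquad V=D'\times D_+,
\end{equation*}
where $\infty\in\Int(D_+\times D_+)$. The first projection induces $f:M\to S^2/D_+$, which extends over $h^0$. For general $m$ take boundary connected sums inside $f^{-1}(*)\setminus U$ and keep a single puncture. We get a map $f:M\to R:=\bigvee^mS^2$ which extends to $W$.

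For a gap set $G$, let $R_G$ be $R$ with $\overline G\subset D'$ removed from each sphere, and let $M_G=f^{-1}(R_G)$. The surface $S^2\setminus\overline G$ is $D_+$ with bands attached. So for $m=1$ the manifold $M_G$ is a punctured $D_+\times S^2$ with $1$-handles attached away from $U$. For all $m$ we conclude:
\begin{itemize}
\item $(M_G,U)$ and $(M\setminus U,V)$ are light bulb pairs;
\item $R_G$ is aspherical, and $f:M_G\to R_G$ is an isomorphism on $\pi_1$.
\end{itemize}
For $X\subset U$ let $\tE(X,M)$ be the homotopy fiber of $\calE(X,M)\to\Map_\p(X,R)$. Define $\tE(X,M_G)$ in the same way using $R_G$. It is a simplicial space in the variable $G$.

\begin{Prop}\label{prop:descent}
The composite
\begin{equation*}
|\tE(U,M_\bullet)|\to\tE(U,M)\to\{\Tot_s\tE(U_\bullet,M)\}_s
\end{equation*}
is a pro-equivalence.
\end{Prop}
\begin{proof}
We first show that
\begin{equation}\label{eq:descent}
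|\tE(X,M_\bullet)|\simeq\tE(X,M)
\end{equation}
when $X$ consists of a collar of the attaching region and $r$ balls. The open sets $\Conf_r(M_G)$ cover $\Conf_r(M)$. Those containing a given configuration are indexed by the gap sets whose closures avoid a given finite set. This poset is a join of copies of $\calP$, hence contractible. By \cite[Theorem~A.3.1]{Lu} we get $|\Conf_r(M_\bullet)|\simeq\Conf_r(M)$, and likewise $|R_\bullet^r|\simeq R^r$. Each $R_G^r$ is connected, so we may pass to fibers and obtain (\ref{eq:descent}). Here $\tE(X,M_G)$ is the universal cover of $\Conf_r(M_G)$, so it is simply connected.

Next let $X=U_{G'}$, and cut its $1$-handles. For $N=M$ or $M_G$ we have $\tE(X,N)\simeq\Tot\tE(X_\bullet,N)$. The codegeneracy $s$-cubes of mapping spaces are cartesian for $s\geq2$, so (E2) also holds for $\tE$. With $q=0$ it gives $N^s\pi_t\tE(X_\bullet,M_G)=0$ for $2s>t+1$. Thus Lemma~\ref{lem:commute} and the previous paragraph prove (\ref{eq:descent}) for $X=U_{G'}$.

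Finally, homotopic arcs in a $4$-manifold are isotopic. Hence $\calE(U_{G'},M_G)\to\Map_\p(U_{G'},R_G)$ is a bijection on components, and its target is homotopy discrete. The space $\Map_\p(U,R_G)$ is contractible. So
\begin{equation*}
\tE(U_{G'},M_G)\simeq\calE(U_{G'},M_G)_0,\qquad\tE(U,M_G)\simeq\calE(U,M_G).
\end{equation*}
By Lemma~\ref{lem:bulb}, the object $Y=\tE(U_\bullet,M_\bullet)$ satisfies the hypotheses of Lemma~\ref{lem:commute}, and $\Tot Y\simeq\tE(U,M_\bullet)$. By (\ref{eq:descent}), $|Y|\simeq\tE(U_\bullet,M)$. Lemma~\ref{lem:commute} completes the proof.
\end{proof}

\subsection{Adding the dual handles}
\begin{Lem}\label{lem:fiber}
The map $\calE(V,M\setminus U)\to\{\Tot_s\Tot_{s'}\calE(V_\bullet,M\setminus U_\bullet)\}_{s,s'}$ is a pro-equivalence.
\end{Lem}
\begin{proof}
By Lemmas~\ref{lem:bulb} and~\ref{lem:commute}, the map $\calE(V,M\setminus U)\to\{\Tot_{s'}\calE(V_\bullet,M\setminus U)\}_{s'}$ is a pro-equivalence. It therefore suffices to show that $\calE(X,M\setminus U)\to\{\Tot_s\calE(X,M\setminus U_\bullet)\}_s$ is one for $X=V_{G'}$. Cutting the $1$-handles of $X$ reduces this to the same statement for $\Conf_r(-)$ in place of $\calE(X,-)$.

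We claim that $\pi^*\pi_t\Conf_r(M\setminus U_\bullet)$ is $\pi_t\Conf_r(M\setminus U)$, concentrated in degree zero. This is enough: the $E_2$-page of the Bousfield--Kan spectral sequence for $\Tot_s$ then has only columns $0$ and $s$, column $0$ comes from $\Conf_r(M\setminus U)$, and the top column maps to zero in the preceding stage.

By the split Fadell--Neuwirth fibrations, it suffices to prove the claim for the spaces $M'\setminus U_\bullet$, where $M'$ is $M$ with finitely many points outside $U$ removed. Let $\Sigma\to M'\setminus U$ be the wedge of the $3$-spheres around the punctures. Each of $M'\setminus U$ and $M'\setminus U_G$ is homotopy equivalent under $\Sigma$ to a wedge of $\Sigma$ and $2$-spheres. Homotopy classes of maps under $\Sigma$ between such spaces are the same as homomorphisms of $H_2$. So $\pi_t$ is obtained by applying a (non-additive) functor to $H_2$. Intersecting with the parts of the cores of $U$ lying in the gaps gives an exact sequence
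\begin{equation*}
0\to H_2(M'\setminus U;\Z)\to H_2(M'\setminus U_G;\Z)\to\Z[\pi_0G]^m\to0.
\end{equation*}
The cosimplicial group $\Z[\pi_0G]$ is corepresentable, hence projective, and its normalized complex is $\Z\xrightarrow{\cong}\Z$. So the inclusion of the constant term is a cosimplicial homotopy equivalence. Every functor preserves these, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Put $F(X)=\calE(X,W)$, and let $\Pi(X)$ be the pro-group $\{\pi_nT_kF(X)\}_k$. The fiber of $F(W_0)\to F(h^0\cup U)$ is $\calE(V,M\setminus U)$. In the model (\ref{eq:models}), the fiber of the corresponding map of towers is the target in Lemma~\ref{lem:fiber}. For $n\geq3$ the two long exact sequences therefore give an exact sequence of pro-groups
\begin{equation}\label{eq:MV}
\pi_nF(W_0)\to\Pi(W_0)\oplus\pi_nF(h^0\cup U)\to\Pi(h^0\cup U).
\end{equation}
Let $\overline F(X)=\hofib(F(X)\to\Map(X,W))$. Since $\overline F(h^0)$ is contractible,
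\begin{equation*}
\overline F(h^0\cup U_G)\simeq\hofib\bigl(\calE(U_G,M)\to\Map_\p(U_G,W)\bigr).
\end{equation*}
As $f$ extends to $W$, the map $\overline F(h^0\cup U_\bullet)\to F(h^0\cup U_\bullet)$ factors through $\tE(U_\bullet,M)$. By Proposition~\ref{prop:descent}, the image of $\{\pi_nT_k\overline F(W_0)\}_k$ in $\Pi(h^0\cup U)$ lies in the image of $\pi_nF(h^0\cup U)$. By (\ref{eq:MV}), its image in $\Pi(W_0)$ lies in the image of $\pi_nF(W_0)$. This inclusion of pro-groups is the assertion of the theorem.
\end{proof}

\section{Decorated graphs}\label{s:graphs}
\subsection{The graph algebras}
We recall the algebra of \cite[\S\S3--4]{CW} in the form we need. Fix a symmetric invertible matrix $(h_{\alpha\beta})$ of size $2m$. A \emph{graph} with $r$ numbered external vertices and $v$ unnumbered internal vertices is a monomial in graded commuting symbols $\omega_{ij}=\omega_{ji}$ of degree $3$ and $a_i^\alpha$ of degree $2$, where $i,j$ are vertices. These are its \emph{edges} and \emph{decorations}. Tadpoles $\omega_{ii}$ are now allowed. Each internal vertex contributes $-4$ to the degree. The valence of a vertex counts both half-edges and decorations. The differential is $d=d_{\rm con}+d_{\rm cut}$, where
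\begin{equation*}
d_{\rm con}=\sum(\mbox{merge $i$ and $j$})\circ\frac{\p}{\p\omega_{ij}},\qquad
d_{\rm cut}=\sum_{i\leq j}\sum_{\alpha,\beta}h_{\alpha\beta}a_i^\alpha a_j^\beta\frac{\p}{\p\omega_{ij}}.
\end{equation*}
The first sum runs over the pairs $i<j$ which are not both external.

Let $\hG(r)$ be the complex of graphs whose internal vertices have valence at least three. It is a commutative dg algebra under gluing along the external vertices. For a nonempty set $S$ of internal vertices of such a graph,
\begin{equation}\label{eq:count}
\deg(\mbox{edges and decorations meeting }S)\geq\tfrac92|S|>4|S|.
\end{equation}
A component without external vertices is a \emph{vacuum component}. As an algebra $\hG(r)=\Vac\otimes\sG(r)$, where $\Vac=\hG(0)$ and $\sG(r)$ is spanned by the graphs without vacuum components. We give $\sG(r)$ the quotient differential. Counting half-edges as in (\ref{eq:count}) shows that $\sG(r)$ is free on generators of degree $\geq2$, finitely many in each degree. So it is a simply connected Sullivan algebra of finite type.

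The graphs in $\sG(r)$ without decorations and tadpoles, with differential $d_{\rm con}$, form Kontsevich's cooperad $\Gr$ (see \cite{LV}). It coacts on $\hG$ and on $\sG$ by maps of dg algebras
\begin{equation*}
\hG(r)\to\hG(r-|S|+1)\otimes\Gr(S),\qquad S\subset\{1,\dots,r\}.
\end{equation*}
To define them, sum over all sets $S'$ consisting of $S$ and some internal vertices. Collapse $S'$ to an external vertex $*$ in the first factor, send an edge $\omega_{ij}$ inside $S'$ to $\omega_{**}\otimes1+1\otimes\omega_{ij}$, and discard the terms whose second factor is not in $\Gr(S)$. The coaction is $\Vac$-linear and preserves the subspaces $\sG(r)$.

\subsection{From a graph cycle to a derivation}
Represent a class in $\calH_{n,g}$ by a functional $\gamma$ on $\GC$, supported in degree $n$ and loop order $g$, with $\gamma\circ d=0$. Extend it by zero to all other graphs in $\Vac$. By (\ref{eq:range}) we may assume $g-1\leq n\leq2g-4$.

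\begin{Lem}\label{lem:xi}
If $m\geq n+1$, there is a functional $\xi$ on $\Vac$ with $\xi\circ d=\gamma$ which is supported on connected graphs of degree $n+1$ that are not trees.
\end{Lem}
\begin{proof}
Work in the complex of indecomposables of $\Vac$, which is spanned by connected graphs. There $d_{\rm cut}$ cuts only non-separating edges. The orthogonal group of $h$ acts on the decorations. Let $\mathsf C$ be the complex of invariants in the span of the graphs with $2p$ decorations and loop order $g-p$, for all $p$. It is a direct summand, and $\gamma$ factors through the projection onto it.

Since $p\leq g\leq m$, the fundamental theorems of invariant theory give a basis of the invariant decorations indexed by perfect matchings. Draw each matched pair as a dashed edge. Then $\mathsf C$ is generated by connected graphs of loop order $g$ and valence $\geq3$, with tadpoles and multiple edges allowed, together with a set of $p$ dashed edges whose removal leaves the graph connected. Such a generator has degree $3e-4v+p\geq g-1+p$, where $e$ counts all edges.

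Filter $\mathsf C$ by the number of vertices. The remaining differential makes one more edge dashed. For each underlying graph we obtain the augmented cochain complex of the independence complex of its cographic matroid, up to a shift, a sign character and coinvariants of a finite group. This matroid has rank $g$, so the cohomology is concentrated in $p=g$ \cite{Bj}. Therefore $\mathsf C$ is acyclic in degrees below $2g-1$. The functional $\gamma$ vanishes on coboundaries, hence on all cocycles of degree $n$, and so $\gamma=\xi\circ d$ for a functional $\xi$ on $\mathsf C^{n+1}$. Trees have $p=g$, and thus degree at least $2g-1>n+1$.
\end{proof}

For $\Gamma\in\sG(r)$, write its differential in $\hG(r)$ as $d\Gamma+\sum\Gamma'\otimes\Gamma''$, where $d\Gamma,\Gamma''\in\sG(r)$ and $\Gamma'$ is the vacuum component separated off by cutting an edge. Define
\begin{equation*}
\delta_\xi\Gamma=\sum\xi(\Gamma')\,\Gamma''.
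\end{equation*}
This is a derivation of $\sG(r)$ of degree $-n$. It commutes with the coaction, because the coaction is $\Vac$-linear and commutes with the differential of $\hG$. Each $\Gamma'$ carries a decoration, so $\xi(d\Gamma')=\gamma(\Gamma')=0$. Applying $\xi\otimes1$ to the identity $d^2=0$ in $\hG(r)$ now gives $\delta_\xi d=(-1)^nd\delta_\xi$.

\section{Configuration space integrals on $W$}\label{s:integrals}
\subsection{Propagators and integrals}
We need a version of the construction of \cite{CW} for bundles with a point at infinity; for closed fibers compare \cite{Pr}. Choose closed $2$-forms $a^1,\dots,a^{2m}$ supported in $\Int W_0$ which give a basis of $H^2(W)$. Choose $(h_{\alpha\beta})$ so that $\sum h_{\alpha\beta}a^\alpha\times a^\beta$ is dual to the diagonal of $W\times W$.

Let $E\to B$ be a framed $W$-bundle, trivialized near infinity. Let $\overline C_r(E)$ be the fiberwise compactification as in Section~\ref{s:setup}, with $e^{-t}$ as the distance to infinity. Let $C_r(E)$ be the open part on which no point is at infinity. The framing makes $C(E)=\{C_r(E)\}_{r\geq0}$ a right module over the unital Fulton--MacPherson operad $\FM_4$.

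\begin{Def}
A \emph{propagator} for $E$ consists of closed extensions of the $a^\alpha$ to $E$ vanishing near infinity, a $3$-form $\theta$ on $\overline C_1(E)$, and a symmetric $3$-form $P$ on $\overline C_2(E)$, such that:
\begin{enumerate}
\item $dP(x,y)=\sum h_{\alpha\beta}a^\alpha(x)a^\beta(y)$;
\item $P=\eta+\theta$ on the diagonal face $\overline C_1(E)\times S^3$;
\item on the faces at infinity $P$ and $\theta$ do not depend on $B$, and on the face where only $y$ is at infinity $P=\nu(y)$ for a $3$-form $\nu$ on $S^3$.
\end{enumerate}
\end{Def}

A propagator for $W$ exists. Choose a symmetric primitive $P$ as in (1) which represents the Thom class of the diagonal, fixing the sign of $h$ so that the normal spheres have integral $1$. Choose $\theta$ with $d\theta=\sum h_{\alpha\beta}a^\alpha a^\beta$. The diagonal face and the two faces with exactly one point at infinity are disjoint, and each is a copy of $\overline C_1(W)\times S^3$, with $H^3=\R$. So an exact correction achieves (2) and (3). We can even arrange that $P=\nu(y)$ near the face in (3), and that $\nu$ and $\theta$ vanish over $D^3\times[0,\infty)$. Then, for some constant $c\geq1$,
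\begin{equation}\label{eq:outer}
P(x,y)=\nu(y)\qquad\mbox{if }t(y)\geq t(x)+c.
\end{equation}

For $\Gamma\in\hG(r)$, substitute $P(x_i,x_j)$ for $\omega_{ij}$, $\theta(x_i)$ for $\omega_{ii}$, and $a^\alpha(x_i)$ for $a_i^\alpha$. Integrating over the internal vertices, with signs as in Section~\ref{s:setup}, gives a form $\phi_E(\Gamma)$ on $C_r(E)$.

This form is smooth on the open stratum, but needs an interpretation where external points collide. We regard a manifold with corners as the simplicial set of smooth maps from the affine hulls $\mathbb A^j$ of the standard simplices. This has the correct homotopy type, as one sees by pushing into the interior. Let $\Omega_j$ be the algebra of continuous forms on $\mathbb A^j$ with continuous distributional differential. It satisfies the Poincar\'e lemma, and it is extendable because it is a module over the polynomial forms. So $\Omega(Y)=\mathrm{Hom}(Y,\Omega_\bullet)$ can be used for real homotopy theory as in \cite[\S\S10, 17]{FHT}.

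\begin{Prop}\label{prop:phi}
The integrals define maps of dg algebras $\phi_E:\hG(r)\to\Omega(C_r(E))$. Through Kontsevich's integrals $\Gr\to\Omega(\FM_4)$, they intertwine the coaction of $\Gr$ and the action of $\FM_4$.
\end{Prop}
\begin{proof}
On the open stratum, multiplicativity is Fubini's theorem. In Stokes' formula the differential of the integrand gives $d_{\rm cut}$. On a face where a set $S$ of vertices collides, the edges inside $S$ become $\eta+\theta$. By Kontsevich's vanishing lemma (see \cite[Chapter~9]{LV}), a product of forms $\eta$ has integral zero over $\FM_4(S)$ if $|S|\geq3$. The faces with $|S|=2$ give $d_{\rm con}$. Consider a face where a set $S$ of internal vertices goes to infinity. Decorations on $S$ vanish there, and the edges meeting $S$ are pulled back from a fixed manifold of dimension $4|S|-1$. So this face contributes zero by (\ref{eq:count}).

Near a collision of external points, use the scales of the nested clusters as coordinates. Up to a unit, the scale of a cluster of external points is the product of the scales of those clusters upstairs which contain exactly these external points. The forgetful map is therefore locally a product of a projection and of maps $\rho=s_1\cdots s_j$. For such a map, the fiber integral of a compactly supported smooth form is $u+u'\,d\rho$ with $u'=O(|\log\rho|^{j-1})$. By dominated convergence $u$ is continuous up to $\rho=0$, where it equals the sum of the integrals over the faces $s_i=0$. A nonnegative smooth function $\rho$ on an affine space satisfies $|d\rho|=O(\sqrt\rho)$ locally. Hence $\phi_E(\Gamma)$ pulls back to a continuous form on each smooth simplex, and the identities above persist by pushing simplices into the interior. The same argument applies to $\FM_4$.

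Over a point obtained by inserting an infinitesimal configuration $S$, the faces of the limiting fiber are indexed by the sets $S'$ in the definition of the coaction. Fubini's theorem and condition (2) give the coaction formula, since Kontsevich's integrals vanish on the discarded graphs \cite[Chapter~9]{LV}.
\end{proof}

For the single manifold $W$, vacuum graphs integrate to zero by (\ref{eq:count}). We obtain $\phi:\sG(r)\to\Omega(C_r(W))$. Let $\mathsf T\subset\sG(1)$ be the dg subalgebra spanned by trees.

\begin{Lem}\label{lem:model}
The maps $\phi$ and the inclusion $\mathsf T\subset\sG(1)$ are quasi-isomorphisms.
\end{Lem}
\begin{proof}
The fiber $\sG(r+1)\otimes_{\sG(r)}\R$ is generated by the algebra generators which involve the vertex $r+1$. It contains the span of $1$, the $a^\alpha_{r+1}$, and the $\omega_{i,r+1}$ for $i\leq r$, with zero differential. The quotient by this span has two kinds of graphs: those in which $r+1$ is univalent and joined to an internal vertex, and those in which $r+1$ has valence at least two. The second kind span a subcomplex. The component of $d$ from the first kind to the second contracts the edge at $r+1$ and is bijective. So the quotient is acyclic.

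The listed elements restrict under $\phi$ to a basis of the cohomology of $W$ minus $r$ points. Induction on $r$, using the Serre spectral sequence of $\Conf_{r+1}(W)\to\Conf_r(W)$, proves the first claim. For $r=0$ the same cancellation works inside $\mathsf T$, which proves the second.
\end{proof}

\subsection{Localizing at an inserted disk}
The next lemma normalizes propagators in the manner of Kuperberg--Thurston \cite{KuT} and Lescop \cite{Le}. We extend $\phi_{E_0}$ by zero to graphs with tadpoles or decorations, and write $C(W_0)$ for the configuration module of $\Int W_0$.

\begin{Lem}\label{lem:local}
Given $w$, there are a propagator for $W$ and a ball in $D^3\times(0,\infty)$ with the following property. For every framed $(D^4,\p)$-bundle $E_0\to S^n$ inserted in this ball, there are propagators for $E_0$ and $E=W\#E_0$ such that, for graphs $\Gamma$ with at most $w$ internal vertices:
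\begin{enumerate}
\item if $\Gamma$ is a connected vacuum graph, then $\phi_E(\Gamma)=\phi_{E_0}(\Gamma)$;
\item if $\Gamma\in\sG(r)$, then $\phi_E(\Gamma)$ restricts on $S^n\times C_r(W_0)$ to the pullback of $\phi(\Gamma)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Increase the constant $c$ in (\ref{eq:outer}) by one. Choose a ball $O\subset D^3\times((w+1)c,\infty)$ of diameter less than $\frac12$, with center $o$. On a slightly larger ball, the difference between $P$ and the Euclidean propagator is closed and vanishes on the diagonal face, which is a deformation retract. After an exact correction we may thus assume that $P$ is Euclidean on $O\times O$.

Rescale the coordinates so that $O=O_{w+4}$, where $O_j=\{|x|\leq j\}$. Choose a smooth function $\kappa(x,y)\in[0,1]$ which vanishes near $\{|x|\leq w+1,\ |y|\geq|x|+1\}$, equals $1$ if $|x|\geq w+2$ or $|y|\leq|x|+\frac12$, and does not depend on $y$ for $|y|\geq w+3$. The formula $(x,y)\mapsto(\kappa(x,y)x,\kappa(y,x)y)$ defines self-maps of $\overline C_2(W)$ and $\overline C_2(\R^4)$. Pull back $P$ and the Euclidean propagator by these maps. We get propagators $P$ and $P_0$ which agree on $O\times O$. Condition (\ref{eq:outer}) still holds, and both propagators satisfy
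\begin{equation}\label{eq:inner}
P(x,y)=P(o,y)\qquad\mbox{if }x\in O_j,\ y\notin O_{j+1},\ 1\leq j\leq w+1.
\end{equation}

Insert $E_0$ in $O_1$. Choose a propagator for $E_0$ which equals $P_0$ whenever one point lies outside $O_2$. This makes sense by (\ref{eq:inner}), and it is possible since $H^i_c(\Conf_2(\Int O_2))=0$ for $i\leq4$. For $E$, use this form when both points lie in $O$, and use $P$ otherwise.

Partition the domain of integration according to the least $j\geq1$ for which $O_{j+1}\setminus O_j$ contains no vertex, and according to the set $S$ of vertices in $O_j$. Then $j\leq w+1$. By (\ref{eq:inner}), each contribution is a product of two factors. The first is a form on $S^n$, obtained by integrating over $S$. The second is an integral over the other internal vertices, with $S$ frozen at $o$, and it does not involve $S^n$.

For a vacuum graph the second factor is a number. It vanishes by (\ref{eq:count}) unless $S$ contains all vertices. The same holds for $E_0$, and the remaining terms agree. This proves (1).

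For (2), the term $S=\emptyset$ is the same as for the trivial bundle. We show that the second factor vanishes if $S\neq\emptyset$. Partition it further according to the first layer $\{ic<t\leq(i+1)c\}$, $0\leq i\leq w$, which contains no vertex, and the set $S'$ of vertices outside $S$ lying beyond that layer. By (\ref{eq:outer}) the integral over $S'$ splits off as a number, which vanishes by (\ref{eq:count}) if $S'\neq\emptyset$. If $S'=\emptyset$, some edge joins $S$ to a vertex $x$ before the layer, because $\Gamma$ has no vacuum component. This edge carries $P(x,o)$, which is zero by (\ref{eq:outer}).
\end{proof}

From now on $n\geq4$ and $m\geq n+1$ are fixed, and we use the propagator and the ball of Lemma~\ref{lem:local} with $w=2n$.

\subsection{Real classes in the Taylor tower}
Right $\FM_4$-modules are presheaves on the simplicial category $\bD$ associated with this operad, whose objects are $0,1,2,\dots$. Let $\bD_k$ be the full subcategory on $0,\dots,k$, and put $C=C(W_0)\simeq C(W)$. The Taylor tower consists of the derived mapping spaces
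\begin{equation*}
T_k:=T_k\calE(W_0,W)\simeq\Map^h_{\bD_k}(C,C)
\end{equation*}
(\cite{BdBW,Tu}; see \cite{Ab} for the framed form). By Proposition~\ref{prop:phi}, the Sullivan realizations $\calX(r)=\mathrm{Hom}(\sG(r),\Omega_\bullet)$ form a presheaf on $\bD$, and $\phi$ is a map $C\to\calX$. Put $T_k^\R=\Map^h_{\bD_k}(C,\calX)$, based at $\phi$.

Choose a cofibrant replacement $Q\to C$ over $\bD_k$. Let $\Der(Q)$ be the complex of families of $\phi$-derivations $\sG(r)\to\Omega(Q(r))$, $r\leq k$, compatible with $\bD_k$. Let $u$ be a volume form on $S^n$ with integral one. A closed derivation $\delta$ of degree $-n$ gives a map $\phi+u\delta:S^n\times Q\to\calX$.

\begin{Lem}\label{lem:real}
This construction and composition with $\phi$ give isomorphisms of real vector spaces
\begin{equation*}
H^{-n}\Der(Q)\cong\pi_nT_k^\R\cong\pi_nT_k\otimes\R .
\end{equation*}
The classes $[\phi\delta_\xi]\in\pi_nT_k\otimes\R$ are compatible as $k$ varies, and vanish for $k=1$.
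\end{Lem}
\begin{proof}
The complements of $k+1$ disjoint closed sets give open covers of the configuration spaces of at most $k$ points. Applying this to parallel cocores of handles, and then to components, expresses $C|_{\bD_k}$ as a finite homotopy colimit of representable presheaves. So we may assume that $Q$ has finitely many cells. For a representable presheaf the assertion is Sullivan's isomorphism
\begin{equation*}
H^{-j}\Der(\sG(r),\R)\cong\pi_j\calX(r)\cong\pi_jC_r(W)\otimes\R\qquad(j\geq1),
\end{equation*}
which applies by Lemma~\ref{lem:model}. Attaching a cell gives compatible long exact sequences for the three functors, and the five lemma proves the general case. Finally $T_1^\R\simeq\Map(W,\calX(1))$, and $\calX(1)$ may be replaced by the realization of $\mathsf T$. The derivation $\delta_\xi$ is zero on $\mathsf T$, because $\xi$ vanishes on trees.
\end{proof}

\section{A character of the Taylor tower}\label{s:character}
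The Kontsevich classes use the structure of a bundle at infinity, which is not part of the data of $T_k$. We recover them from the action of $T_k$ on the factorization homology of a deformed Weyl algebra.

\subsection{The coefficient ring}
Let $\calO$ be the free graded commutative algebra on $x=(q_1,\dots,q_{3n},p_1,\dots,p_{3n})$, with $\deg q_l=0$ and $\deg p_l=3$. Put $\square=\sum_l\p_{q_l}\p_{p_l}$. On a tensor power of $\calO$, let $\square_{ii}$ be $\square$ acting on the $i$-th factor, and let
\begin{equation*}
\square_{ij}=\sum_l\bigl(\p_{q_l}^{(i)}\p_{p_l}^{(j)}+\p_{q_l}^{(j)}\p_{p_l}^{(i)}\bigr)\quad(i\neq j),\qquad
\{f_1,f_2\}=\mathrm{mult}\,\square_{12}(f_1\otimes f_2).
\end{equation*}
Let $J$ be the universal power series in $x$ of total degree $4$ with no terms of order less than three. Give its coefficients of order $j$ the \emph{weight} $j-2$. Let $\Lambda$ be the free graded commutative algebra on these coefficients, modulo the relation $\square J=0$ and all elements of weight greater than $w=2n$. The formula
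\begin{equation}\label{eq:MC}
d_\Lambda J+\tfrac12\{J,J\}=0
\end{equation}
defines a weight preserving differential on $\Lambda$. It respects the relation because $\square$ is a derivation of the bracket. Let $A=\Lambda\otimes\calO$, with differential $d_A=d_\Lambda+\{J,-\}$.

Take copies $y_\alpha=(q_{\alpha,l},p_{\alpha,l})$ of $x$, for $1\leq\alpha\leq2m$, with degrees lowered by two. Write $y_\alpha\p=\sum_l(q_{\alpha,l}\p_{q_l}+p_{\alpha,l}\p_{p_l})$. Put $\square_y=\sum h_{\alpha\beta}\p_{q_{\alpha,l}}\p_{p_{\beta,l}}$, with associated bracket $\{-,-\}_y$. For $\mathbf f\in A^{\otimes r}$, the tensor power being over $\Lambda$, set
\begin{equation*}
\Phi(\mathbf f)=\sum_{v=0}^{w}\frac1{v!}\,\mathrm{mult}\circ\exp\Bigl(\sum_{i\leq j}\omega_{ij}\square_{ij}+\sum_{i,\alpha}a_i^\alpha\,y_\alpha\p^{(i)}\Bigr)(\mathbf f\otimes J^{\otimes v}).
\end{equation*}
This is a finite sum of graphs of arbitrary valence, with coefficients in $\Lambda[x,y]$. The copies of $J$ sit at the internal vertices. We have
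\begin{equation}\label{eq:Phi}
(d+d_\Lambda-\square_y)\Phi(\mathbf f)=\Phi(d_A\mathbf f).
\end{equation}
Indeed, $d_{\rm cut}$ and $\square_y$ both insert the operator $\sum_{i\leq j}\sum h_{\alpha\beta}a_i^\alpha a_j^\beta\square_{ij}$. Contracting $\omega_{ij}$ replaces the functions at $i$ and $j$ by their bracket; tadpoles at the new vertex come out correctly because $\square_{ij}^2=0$. The pairs of internal vertices cancel against $d_\Lambda J$ by (\ref{eq:MC}), and the remaining pairs give $\{J,-\}$.

Let $\Phi_0=\Phi|_{x=0}$. Since $J$ has order at least three, $\Phi_0$ takes values in $\hG(r)\otimes\Lambda[y]$. Let $\Phi'$ be the part of $\Phi$ whose graphs lie in $\sG(r)$. Then
\begin{equation}\label{eq:exp}
\Phi_0=e^{\Theta}\cdot\Phi'|_{x=0},
\end{equation}
where $\Theta\in\Vac\otimes\Lambda[y]$ is the sum of the connected vacuum terms. For a graph cycle $\gamma$ as in Section~\ref{s:graphs}, put $\gamma(J)=(\gamma\otimes1)\Theta\in\Lambda^{-n}$. The next lemma is a form of Kontsevich's theorem on graphs and Hamiltonian vector fields \cite{Ko93}.

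\begin{Lem}\label{lem:inj}
The map $\calH_n\to H^{-n}(\Lambda)$, $\gamma\mapsto\gamma(J)$, is injective.
\end{Lem}
\begin{proof}
The group $GL_{3n}$ acts on the $q_l$ and dually on the $p_l$, and its invariants form a direct summand of the complex $\Lambda$. A graph of valence $\geq3$ and weight $2e-2v\leq2n$ has at most $3n$ edges. By the fundamental theorems of invariant theory, the invariants are therefore the space of such graphs with directed odd edges and without tadpoles. Tadpoles are excluded by $\square J=0$. On each edge, replace the two directions by their sum and their difference. The differential splits a vertex and inserts an edge of the first type. So the connected graphs with all edges of the first type span a direct summand. The map $\gamma\mapsto\gamma(J)$ identifies it with the dual of $\GC$ in loop orders $g\leq n+1$, and these account for all of $\calH_n$.
\end{proof}

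\subsection{A fundamental cycle}
The terms of $\Phi$ with graphs in $\Gr(r)$, followed by Kontsevich's integrals, make $A$ an algebra over the chains of $\FM_4$. By the Leibniz rule, substituting such a term into $\Phi$ is dual to the coaction of Section~\ref{s:graphs}. For a presheaf $Y$ on $\bD$, let
\begin{equation*}
\textstyle\int_YA=C_*(Y)\otimes^{\mathbb L}_{C_*(\bD)}A^{\otimes\bullet}
\end{equation*}
be its factorization homology complex, where $C_*$ denotes chains. We use the same construction over $\bD_k$.

Let $\mu_0$ be the product of all the odd variables $p_{\alpha,l}$, and let $\ell:\Lambda[y]\to\Lambda$ take the coefficient of the monomial $\mu_0$. Then $\ell\circ\square_y=0$. Suppose that $\psi:\hG\to\Omega(Y)$ is a family of dg algebra maps compatible with the coaction. By (\ref{eq:Phi}) it defines a chain map, up to a fixed shift,
\begin{equation*}
\lambda_\psi:{\textstyle\int_YA}\to\Lambda,\qquad\sigma\otimes\mathbf f\mapsto\ell\int_\sigma\psi\Phi_0(\mathbf f),
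\end{equation*}
which is natural in $(Y,\psi)$.

\begin{Lem}\label{lem:mu}
There is a cycle $\mu\in\int_CA$ with $[\lambda_\phi(\mu)]=1\in H^0(\Lambda)$.
\end{Lem}
\begin{proof}
Project (\ref{eq:Phi}) to $\sG(r)$. Additional terms arise by contracting an edge at an internal vertex of valence less than three. A univalent vertex gives $L_x=\{J,-\}$, acting on the variables $x$. A vertex with one edge and one decoration gives $L_y=\{S,-\}_y$, where
\begin{equation*}
S=\tfrac12\sum h^{\alpha\beta}(y_\alpha\p)(y_\beta\p)J,\qquad(h^{\alpha\beta})=(h_{\alpha\beta})^{-1}.
\end{equation*}
For a vertex with two edges the two contractions cancel. So $\sigma\otimes\mathbf f\mapsto\int_\sigma\phi\Phi'(\mathbf f)$ is a chain map
\begin{equation*}
\varrho:{\textstyle\int_CA}\to(\Lambda[x,y],\ d_\Lambda+L_x+L_y-\square_y).
\end{equation*}
Applying $\frac12\sum h^{\alpha\beta}(y_\alpha\p)(y_\beta\p)$ to (\ref{eq:MC}) gives $d_\Lambda S+L_xS+\frac12\{S,S\}_y=0$. Also $\square_yS=2m\,\square J=0$. Hence the differential of the target equals $e^S(d_\Lambda+L_x-\square_y)e^{-S}$, and $e^S\mu_0$ is a cycle.

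The map $\varrho$ is a quasi-isomorphism. To see this, filter first by weight and then by polynomial degree. The first filtration is finite, and the second is increasing and exhaustive. On the associated graded, $\FM_4$ acts on $\calO$ through its commutative product. The map becomes the tensor product of $\Lambda$ with the standard equivalence
\begin{equation*}
\textstyle\int_W\mathrm{Sym}(\calO_1)\simeq\mathrm{Sym}(C_*(W)\otimes\calO_1)\simeq\mathrm{Sym}(H_*(W)\otimes\calO_1)
\end{equation*}
of \cite[\S5]{AF}. Here $\calO_1$ is the span of the variables $x$, and the last map integrates the forms $1$ and $a^\alpha$.

Choose $\mu$ with $[\varrho(\mu)]=[e^S\mu_0]$. Setting $x=0$ is a chain map to $(\Lambda[y],d_\Lambda-\square_y)$ which sends $S$ to zero. Thus $[\lambda_\phi(\mu)]=\ell(\mu_0)=1$.
\end{proof}

Fix $k$ so large that $\mu$ is defined over $\bD_k$, and lift it to $Q$. The presheaf $\calX$ carries a tautological map $\tau:\hG\to\sG\to\Omega(\calX)$. For $z:S^n\times Q\to\calX$ define
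\begin{equation*}
\chi(z)=\bigl[\lambda_\tau\bigl(z_*([S^n]\times\mu)\bigr)\bigr].
\end{equation*}
This depends only on the homotopy class of $z$. For $z=\phi+u\delta$ it is obtained by pairing $\ell\,\delta\Phi'|_{x=0}$ with $\mu$, so it is linear in $\delta$. By Lemma~\ref{lem:real} we get a linear map
\begin{equation*}
\chi:\pi_nT_k\otimes\R\to H^{-n}(\Lambda).
\end{equation*}

\subsection{Two evaluations}
\begin{Prop}\label{prop:alg}
For $\gamma$ and $\xi$ as in Lemma~\ref{lem:xi}, we have $\chi[\phi\delta_\xi]=\pm\gamma(J)$.
\end{Prop}
\begin{proof}
Let $\mathsf B$ be the dg algebra with basis $1,\epsilon,d\epsilon$, where $\deg\epsilon=n$ and all products of $\epsilon$ and $d\epsilon$ vanish. Define an algebra map $\psi:\hG(r)\to\mathsf B\otimes\sG(r)$ by
\begin{equation*}
\psi(\Gamma)=\begin{cases}
\gamma(\Gamma)\epsilon+\xi(\Gamma)d\epsilon&\mbox{if $\Gamma$ is a connected vacuum graph,}\\
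\Gamma+\epsilon\,\delta_\xi\Gamma&\mbox{if }\Gamma\in\sG(r).
\end{cases}
\end{equation*}
It commutes with the coaction. It commutes with $d$ on vacuum graphs because $\xi\circ d=\gamma$. For $\Gamma\in\sG(r)$, both $\psi d$ and $d\psi$ give $d\Gamma+\epsilon\,\delta_\xi d\Gamma+d\epsilon\,\delta_\xi\Gamma$.

Pairing $\ell\,\phi\psi\Phi_0$ with $\mu$ therefore gives a cocycle in $\mathsf B\otimes\Lambda$. The coefficient of $\epsilon$ in such a cocycle is a coboundary in $\Lambda$. By (\ref{eq:exp}), this coefficient represents $\pm\chi[\phi\delta_\xi]\pm\gamma(J)\lambda_\phi(\mu)$. Now apply Lemma~\ref{lem:mu}.
\end{proof}

Let $E\to D^{n+1}$ be a framed $W$-bundle, trivialized near infinity, whose restriction to $S^n$ is $W\#E_0$. The inclusions $W_0\subset E_b$ for $b\in S^n$, followed by a trivialization of $E$, define a class $z(E)\in\pi_n\calE(W_0,W)$.

\begin{Prop}\label{prop:geom}
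We have $\chi(z(E))=\pm Z(E_0)(J)$.
\end{Prop}
\begin{proof}
Extend the propagator of Lemma~\ref{lem:local} from $S^n$ to $D^{n+1}$, first the $a^\alpha$, then $\theta$, then $P$. The obstructions lie in degrees at most four in the cohomology of products of $(D^{n+1},S^n)$ with other pairs. These groups vanish because $n\geq4$.

The image of $z(E)$ in $\pi_nT_k$ is represented by the maps of presheaves
\begin{equation*}
S^n\times C\xrightarrow{\ i\ }C(E)\xleftarrow[\simeq]{\ i_0\ }C,
\end{equation*}
where $i_0$ is the restriction of $i$ to the base point. By Lemma~\ref{lem:local}, $\lambda_{\phi_E}\circ i_{0*}=\lambda_\phi$. Hence $\chi(z(E))$ is the class of $\lambda_{\phi_E}(i_*([S^n]\times\mu))$. By (\ref{eq:exp}) and Lemma~\ref{lem:local}, this equals
\begin{equation*}
\pm\lambda_\phi(\mu)\int_{S^n}\exp\phi_{E_0}(\Theta).
\end{equation*}
The exponent is a cocycle of positive form degree, so its class lies in $H^n(S^n)\otimes H(\Lambda)$ and has square zero. The integral is therefore cohomologous to $\int_{S^n}\phi_{E_0}(\Theta)=Z(E_0)(J)$.
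\end{proof}

\section{Proof of Theorems~\ref{thm:precise} and~\ref{thm:main}}
\begin{Lem}\label{lem:disk}
Every element of $\pi_n\calE(W_0,W)$, $n\geq4$, has a nonzero multiple of the form $z(E)$.
\end{Lem}
\begin{proof}
Let $Y=S^3\times[0,T]$ contain the ball of Lemma~\ref{lem:local} in its interior, and put $W_1=W_0\cup Y$. By isotopy extension,
\begin{equation*}
\pi_n\calE(W_0,W)\cong\pi_{n+1}\bigl(B\Diff^\fr_\p(W_1),B\Diff^\fr_\p(Y)\bigr).
\end{equation*}
The classes $z(E)$ are those coming from $\pi_{n+1}(B\Diff^\fr_\p(W_1),B\Diff^\fr_\p(D^4))$. By the exact sequence of the triple, it suffices to show that $B\Diff^\fr_\p(D^4)\to B\Diff^\fr_\p(Y)$ is rationally onto on $\pi_n$. The spaces of framings of $D^4$ and $Y$ relative to the boundary have finite $\pi_j$ for $j\geq3$, so we may forget the framings. Filling in one boundary sphere of $Y$ gives the usual splitting
\begin{equation*}
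\pi_nB\Diff_\p(Y)\cong\pi_nB\Diff_\p(D^4)\oplus\pi_nSO(4),
\end{equation*}
and the last group is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
(1) Let $k$ be as in the definition of $\chi$, and choose $K$ by Theorem~\ref{thm:tower}. Given $\gamma\in\calH_{n,g}$, choose $\xi$ by Lemma~\ref{lem:xi}. By Lemma~\ref{lem:real}, the class $[\phi\delta_\xi]\in\pi_nT_K\otimes\R$ is a real linear combination of elements of $\ker(\pi_nT_K\to\pi_nT_1)$. Theorem~\ref{thm:tower} and Lemma~\ref{lem:disk} give bundles $E^j$, with boundaries $W\#E_0^j$, and real numbers $c_j$ such that
\begin{equation*}
[\phi\delta_\xi]=\sum_jc_j\,z(E^j)\qquad\mbox{in }\pi_nT_k\otimes\R.
\end{equation*}
Apply $\chi$. By Propositions~\ref{prop:alg} and~\ref{prop:geom}, we have $\gamma(J)=\sum_j\pm c_jZ(E_0^j)(J)$ in $H^{-n}(\Lambda)$. Lemma~\ref{lem:inj} gives $\gamma=\sum_j\pm c_jZ(E_0^j)$. Each $W\#E_0^j$ is trivial because it extends over $D^{n+1}$.

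(2) Regard $W_1$, for large $T$, as $D^4\#m(S^2\times S^2)$. Decompose $D^4\times I$ into a cobordism $Y_-$ from $D^4$ to $W_1$, with $m$ trivial $2$-handles, and a cobordism $Y_+$ from $W_1$ to $D^4$, with $m$ cancelling $3$-handles. The handles may be taken disjoint from the product of the insertion ball with $I$. Inserting $E_0\times I$ in $Y_+$ gives a bundle of cobordisms from $W_1\#E_0$ to $E_0$. Glue it to $S^n\times Y_-$ by a pointed trivialization of $W_1\#E_0$. The result is the required bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\geq4$ this is Theorem~\ref{thm:precise}. For $n=2,3$ we have $\calH_n=\calH_{n,n+1}$ by (\ref{eq:range}), so Theorem~\ref{thm:trivalent} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The base component of $B\Diff^\fr_\p(D^4)$ is an $H$-space, hence rationally a product of Eilenberg--MacLane spaces. On such a space, classes which are linearly independent on the image of the Hurewicz map are algebraically independent. This gives (1).

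Borinsky \cite[Theorem~1.2]{Bo} proved that $\sum_n\dim\calH_{n,g}>(cg)^g$ for $0<c<(2\pi e)^{-1}$ and all large even $g$. With (\ref{eq:range}) this gives (2).

By Brown's theorem \cite{Br}, the Grothendieck--Teichm\"uller Lie algebra contains a free Lie algebra with one generator in each odd weight $\geq3$. So $\calH_{2g-4,g}\neq0$ for $g=5$ and for all $g\geq7$, which gives (3).

For (4), use $\Diff(S^4)\simeq O(5)\times\Diff_\p(D^4)$ and the surjectivity of $Z\circ\p_*$. Lin and Xie \cite[Theorem~1.4 and \S2]{LX} extend the integral of each graph cocycle to framed topological disk bundles, so $Z$ also factors through $\pi_{n+4}\mathrm{Top}(4)\otimes\R$.
\end{proof}

\end{document}
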